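\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\oo}{\mathfrak o}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cc}{\mathbf c}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\adj}{adj}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Representation growth of special linear groups]
{Representation growth of special linear groups in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\oo$ be the ring of integers of a non-archimedean local field and let
$\alpha$ be the degree of representation growth of $\SL_n(\oo)$. We prove that
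$\alpha\le \frac34+\frac6{n-1}$, with no restriction on the characteristic.
We also prove that $\alpha\le 1$, except possibly for $\SL_3$ in characteristic
$3$ and $\SL_4$ in characteristic $2$. As an application, for $n\ge3$ the degree
of representation growth of $\SL_n(\F_q[t])$ is at most $\frac34+\frac7{n-1}$.
Bounds independent of $n$ were known, from work of Aizenbud, Avni and Budur,
when the characteristic is zero or large compared with $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group. Its representation zeta function is the series
$\zeta_\Gamma(s)=\sum_\rho(\dim\rho)^{-s}$, where $\rho$ runs through the finite
dimensional irreducible complex representations of $\Gamma$, taken continuous if
$\Gamma$ is profinite. The abscissa of convergence $\alpha(\Gamma)$ is the
\emph{degree of representation growth}: it is the infimum of the numbers $s$
such that $\Gamma$ has $O(N^s)$ irreducible representations of dimension at most
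$N$. We are concerned with $\Gamma=\SL_n(\oo)$, where $\oo$ is the ring of
integers of a non-archimedean local field $K$. The main example is
$\SL_n(\F_p[[t]])$ with $p$ fixed and $n$ large.

One has $\alpha(\SL_2(\oo))=1$ for every $\oo$ (see \cite{J}, \cite{HS} and,
for characteristic $2$, \cite{MS}). Larsen and Lubotzky \cite{LL} proved that
$\alpha(\SL_n(\oo))\ge\frac1{15}$ for all $n$, and they raised the question of
upper bounds which do not depend on the rank. For $K$ of characteristic $0$,
Aizenbud and Avni \cite{AA1} obtained the bound $22$. Budur \cite{Bu} lowered it
to $2$, and this value was extended to other semisimple groups in \cite{HSS}. By
\cite{AA2} such bounds also hold for arithmetic groups, and in all
characteristics outside a finite set of primes depending on $n$. For a fixed
prime $p$ these results give no bound which is uniform in $n$. We show that for
every $K$ and every $n\geq2$
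$$\alpha(\SL_n(\oo))\le \frac34+\frac6{n-1}.$$
We also show that $\alpha(\SL_n(\oo))\le1$ whenever the pair
$(n,\operatorname{char}K)$ is different from $(3,3)$ and $(4,2)$. By the case
$n=2$, no smaller constant works for all $n$. Finally, if $\mathcal O$ is a ring
of $S$-integers in any global function field and $n\ge3$, we prove that
$\alpha(\SL_n(\mathcal O))\le\frac34+\frac7{n-1}$. This answers the question of
Larsen and Lubotzky for special linear groups in every positive characteristic.
We do not claim that the constant $\frac34$ is optimal.

As in \cite{AA1}, we use a formula of Frobenius to pass from representations to
solutions of commutator equations, and then degenerate the equations. The
relation of a closed orientable surface group, used there, only sees the values
of $\zeta_\Gamma$ at even integers. We consider instead a single commutator which
is required to lie in a unipotent subgroup $H$. This counts each representation
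with the dimension of an eigenspace of $H$ as a weight, and we show that the
weight can be taken to be roughly $(\dim\rho)^{1/4}$.

In characteristic $0$ the solutions are counted by resolving singularities. In
positive characteristic estimates of this kind are more delicate (compare
\cite{GH}), and our substitute for a resolution is Frobenius splitting. A
splitting which is compatible with a hypersurface and with one of its points
leads to a volume form fixed by the Cartier operator. By the theorem of Bloch,
Gabber and Kato this form is a sum of logarithmic forms, and those can be
integrated directly.

Here is an outline. Section 2 fixes notation. Section 3 relates Frobenius
splittings to logarithmic forms, and Section 4 derives the volume estimate
(Proposition \ref{volume}) on which everything else rests. In Section 5 we check
that the commutator equations satisfy the hypothesis of this estimate, and in
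Section 6 we count their solutions. Section 7 contains the lower bounds for
eigenspaces of unipotent subgroups. The main theorem and its application to
arithmetic groups are proved in Section 8. Section 9 covers local fields of
characteristic $0$.

\section{Notation}

The letter $K$ stands for a non-archimedean local field, with ring of integers
$\oo$, uniformizer $\varpi$ and residue field $\F_q$ of characteristic $p$. We
put $R_m=\oo/\varpi^m\oo$. The absolute value is normalized by
$|\varpi|=q^{-1}$ and is extended to an algebraic closure of $K$. The Haar
measure $\vol$ on $K^d$ gives $\oo^d$ volume $1$. Until Section 9 we assume that
$K$ has positive characteristic, so that $\oo=\F_q[[\varpi]]$.

Unless otherwise stated $n\ge3$. For $k\le n$ we place $\GL_k$ in the upper left
corner of $\GL_n$. Let $U_k\subset\GL_k$ be the group of upper unitriangular
matrices and $P_k\subset\GL_k$ the group of matrices with last row
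$(0,\dots,0,1)$. For $1\le b\le n-1$ let $H_b\subset U_n$ consist of the matrices
whose upper left $b\times b$ block is the identity. Then
$U_n=U_b\ltimes H_b$ and $\dim H_b=\binom n2-\binom b2$.

We write $\iota$ for the automorphism of $\GL_k$ given by the inverse transpose
followed by conjugation with an antidiagonal matrix of alternating signs. It
preserves $U_k$, and $\iota(u)_{j,j+1}=u_{k-j,k-j+1}$ for $u\in U_k$. For $k=n$,
the group $\iota(H_b)$ consists of the elements of $U_n$ whose lower right
$b\times b$ block is the identity. The twist of a representation $V$ by $\iota$
is denoted $V^\iota$.

Commutators are $[g_1,g_2]=g_1g_2g_1^{-1}g_2^{-1}$. If $\psi$ is a linear
character of a group $H$ acting on $V$, then $V^{H,\psi}$ is the
$\psi$-eigenspace. The \emph{level} of a representation of $\SL_n(\oo)$ is the
least $m\ge0$ such that it factors through $\SL_n(R_m)$.

\section{Frobenius splittings and logarithmic forms}

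In this section $k$ is a finite field of characteristic $p$ and
$z=(z_1,\dots,z_d)$ is a set of variables.

\subsection{The trace map}
Let $\Tr:k[z]\to k[z]$ be the additive map which sends
$\lambda z^{p\beta}(z_1\cdots z_d)^{p-1}$ to $\lambda^{1/p}z^\beta$ and kills all
terms not of this form. It satisfies $\Tr(f^pg)=f\Tr(g)$. For $\Phi\in k[z]$ put
$$\sigma_\Phi(f)=\Tr(\Phi^{p-1}f).$$
On the open set where $\sigma_\Phi(1)$ is invertible, the map
$\sigma_\Phi/\sigma_\Phi(1)$ is a Frobenius splitting compatible with the
hypersurface $\Phi=0$ (see \cite[Sect.~1.3]{BK}).

\subsection{Admissible polynomials}
A \emph{weight} assigns a real number to each variable, and is extended
additively to monomials. If a polynomial has a unique term of least weight, we
call that term \emph{initial}. The \emph{lowest form} of a nonzero polynomial is
its nonzero homogeneous component of least degree. We say that $\Phi\in\Z[z]$ is
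\emph{admissible} if, for some weight, its lowest form has initial term
$\pm z_1\cdots z_d$. Initial terms of this shape are a standard source of
Frobenius splittings \cite{Kn2}.

\begin{lem}\label{fixed}
Let $\Phi$ be admissible. For every prime $p$ there are a finite field $k$ of
characteristic $p$ and a polynomial $u\in k[z]$ with $\sigma_\Phi(u)=u$ and
$u(0)=1$.
\end{lem}
\begin{proof}
Write $\sigma=\sigma_\Phi$. Modulo $p$, the lowest form of $\Phi^{p-1}$ has
initial term $(z_1\cdots z_d)^{p-1}$. So the coefficient of this monomial in
$\Phi^{p-1}f$ is $f(0)$, which means that
\begin{equation}\label{origin}
\sigma(f)(0)=f(0)^{1/p}.
\end{equation}
The map $\sigma$ preserves the finite set of polynomials in $\F_p[z]$ of degree
at most $\deg\Phi$. Hence some iterate $f=\sigma^i(1)$ satisfies $\sigma^e(f)=f$
for some $e\ge1$. By \eqref{origin} we have $f(0)=1$. Take $k=\F_{p^e}$, choose
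$\lambda\in k$ of trace $1$ over $\F_p$, and put
$u=\sum_{j=0}^{e-1}\sigma^j(\lambda f)$. Since $\sigma^e(\lambda f)=\lambda f$ we
have $\sigma(u)=u$, and $u(0)=\sum_j\lambda^{p^{-j}}=1$.
\end{proof}

\subsection{Logarithmic forms}
Put $dz=dz_1\wedge\dots\wedge dz_d$. The Cartier operator on the $d$-forms of the
field $k(z)$ is given by
$$\mathcal C\big(gf^{-p}\,dz\big)=\Tr(g)f^{-1}\,dz
\qquad(f,g\in k[z],\ f\neq0).$$
The next statement is the surjectivity part of the Bloch--Gabber--Kato theorem,
for the field $k(z)$ and forms of top degree (see \cite[Thm.~2.1]{BlK} or
\cite[Ch.~9]{GS}).

\begin{thm}\label{BGK}
Every $d$-form $\omega$ of $k(z)$ with $\mathcal C(\omega)=\omega$ is a finite
sum of forms $\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_d}{g_d}$ with
$g_i\in k(z)^\times$.
\end{thm}

We write $\Jac$ for the Jacobian determinant with respect to $z$.

\begin{cor}\label{dlog}
Let $\Phi$, $k$ and $u$ be as in Lemma \ref{fixed}. Then $u/\Phi$ is a finite sum
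of rational functions $\pm\Jac(g_1,\dots,g_d)/(g_1\cdots g_d)$, where the $g_i$
are nonzero elements of $k[z]$.
\end{cor}
\begin{proof}
We have $\mathcal C(u\,dz/\Phi)=\sigma_\Phi(u)\,dz/\Phi=u\,dz/\Phi$. Apply
Theorem \ref{BGK}, write each $g_i$ as a quotient of polynomials, and expand.
\end{proof}

\section{A volume estimate}

We begin with a crude bound which holds for all polynomials.

\begin{lem}\label{crude}
Let $P\in\F_q[z_1,\dots,z_d]$ be nonzero of degree at most $A$, and let
$0<\varepsilon\le1$. Then
$\vol\{z\in\oo^d:|P(z)|<\varepsilon^{dA}\}\le dA\varepsilon$.
\end{lem}
\begin{proof}
For $d=0$ the set is empty. For $d>0$ let $P_0(z_1,\dots,z_{d-1})$ be the leading
coefficient of $P$ with respect to $z_d$. By induction, the points with
$|P_0|<\varepsilon^{(d-1)A}$ have volume at most $(d-1)A\varepsilon$. Fix any
other value of $(z_1,\dots,z_{d-1})$. If $|P(z)|<\varepsilon^{dA}$, then $z_d$ is
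at distance less than $\varepsilon$ from one of the at most $A$ roots of $P$ in
the algebraic closure of $K$. These $z_d$ form a set of volume at most
$A\varepsilon$.
\end{proof}

\begin{prop}\label{volume}
Let $\Phi\in\Z[z_1,\dots,z_d]$ be admissible. There is a constant $C$, depending
only on $\Phi$ and $p$, such that for all integers $M\ge1$
$$\vol\{z\in(\varpi\oo)^d:|\Phi(z)|\le q^{-M}\}\le CM^dq^{-M}.$$
\end{prop}
\begin{proof}
Fix $k$, $u$ and an expression for $u/\Phi$ as in Corollary \ref{dlog}. These
depend only on $\Phi$ and $p$. Embed $k$ in the algebraic closure of $K$, and let
$(\beta_l)$ be a basis of the compositum $k\F_q$ over $\F_q$. It has at most
$[k:\F_p]$ elements. Any $g\in k[z]$ can be written as $\sum_l\beta_lg^{(l)}$ with
$g^{(l)}\in\F_q[z]$, and then $|g(z)|=\max_l|g^{(l)}(z)|$ for $z\in K^d$.

Expand the Jacobians in our expression by multilinearity, and note that $|u|=1$
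on $(\varpi\oo)^d$. We obtain a finite set $\mathcal F$ of $d$-tuples
$f=(f_1,\dots,f_d)$ of nonzero polynomials over $\F_q$ such that
\begin{equation}\label{pointwise}
\frac1{|\Phi(z)|}\le\sum_{f\in\mathcal F}\frac{|\Jac(f)(z)|}{|f_1(z)\cdots f_d(z)|}
\end{equation}
at all points of $(\varpi\oo)^d$ where no denominator vanishes. Let $P\in\F_q[z]$
be the product of $\Phi$ and of all the $f_i$ which occur. The numbers
$|\mathcal F|$ and $\deg P$ are bounded by an integer $A$ depending only on $\Phi$
and $p$.

Let $E$ be the set in the statement, and let $E'$ be the part of it where
$|P|\ge q^{-dAM}$. By Lemma \ref{crude}, $\vol(E\setminus E')\le dAq^{-M}$. Each
$f\in\mathcal F$ maps $E'$ into
$$Y=\{y\in K^d:\ q^{-dAM}\le|y_i|\le1\text{ for all }i\}.$$
On the locus $\Jac(f)\ne0$ the map $f$ is a local analytic isomorphism, and by
B\'ezout's theorem its fibres there have at most $A^d$ points. The change of
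variables formula \cite[Sect.~7.4]{I} gives
$$\int_{E'}\frac{|\Jac(f)|}{|f_1\cdots f_d|}\,dz\le
A^d\int_Y\frac{dy}{|y_1\cdots y_d|}\le A^d(dAM+1)^d.$$
Integrating \eqref{pointwise} over $E'$ we find
$q^M\vol(E')\le A^{d+1}(dAM+1)^d$, and the result follows.
\end{proof}

\section{The commutator equations}

Let $x=(x_{ij})$ and $y=(y_{ij})$ be $n\times n$ matrices of variables, and
define a matrix of polynomials by
$$F=(xy-yx)\adj\big((1+y)(1+x)\big).$$
If $g_1=1+x$ and $g_2=1+y$ are specialized to invertible matrices over some ring,
then $F=\det(g_1g_2)([g_1,g_2]-1)$. The lowest form of the entry $F_{ij}$ is
$$f_{ij}=\sum_v x_{iv}y_{vj}-\sum_u y_{iu}x_{uj}.$$
The monomials in this expression are distinct, except that $x_{ii}y_{ii}$ occurs
twice and cancels when $i=j$.

\subsection{A family of weights}
Let $u\mapsto\kappa_u$ be a bijection from $\{1,\dots,n\}$ to $\{0,\dots,n-1\}$,
and let $\tau_u\ge0$ and $\mu_u$ be real numbers. Define a weight $w$ by
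$$w(x_{uv})=\kappa_v^2-2u\kappa_v+\tau_u-\mu_u,\qquad
w(y_{vu})=2u\kappa_v+\mu_u .$$
Then
\begin{align}
w(x_{iv}y_{vj})&=(\kappa_v-i+j)^2-(i-j)^2+\tau_i-\mu_i+\mu_j,\label{xy}\\
w(y_{iu}x_{uj})&=\tau_u-2u(\kappa_j-\kappa_i)+\kappa_j^2.\label{yx}
\end{align}
The numbers $\mu_u$ separate $xy$ from $yx$, as in Knutson's degeneration of the
commuting variety \cite{Kn1}. Quadratic weights of this kind were applied to
matrix multiplication by Strassen \cite{St}.

For $i\ge j$ let $m_{ij}=x_{iv}y_{vj}$, where $v$ is determined by
$\kappa_v=i-j$. Call $x_{uv}$ \emph{spare} if $\kappa_v\ge u$, and call $y_{vu}$
\emph{spare} if $\kappa_v+u>n$. We will use three facts, which are immediate from
these definitions and from \eqref{xy} and \eqref{yx}.
\begin{enumerate}
\item[(a)] The $m_{ij}$ are pairwise coprime and contain no spare variable.
\item[(b)] Among the monomials $x_{iv}y_{vj}$, $1\le v\le n$, the monomial
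$m_{ij}$ is the only one of least weight.
\item[(c)] If $\tau_i<\kappa_i^2$, then $m_{ii}$ is the initial term of $f_{ii}$.
\end{enumerate}

Suppose that the lowest forms of some polynomials have initial terms which are,
up to sign, pairwise coprime squarefree monomials. Then the product of these
polynomials becomes admissible after multiplication by the variables which occur
in none of the initial terms. This is how the next two results are proved.

\subsection{The general linear group}
Let $1\le b\le n-1$ and $a=n-b$. Let $S_b$ be the set of pairs $(i,j)$ such that
\begin{itemize}
\item $i\ge j$ and $(i,j)\ne(a,a)$, or
\item $a<i<j$ and $j>b+1$.
\end{itemize}
If $[g_1,g_2]\in\iota(H_b)$, then $F_{ij}=0$ for all $(i,j)\in S_b$. Let
$\delta_b$ be the number of pairs with $a<i<j\le b+1$, so that
\begin{equation}\label{size}
|S_b|=n^2-\dim H_b-1-\delta_b .
\end{equation}
We have $\delta_1=0$. For $b=\lfloor n/2\rfloor+1$ we have $\delta_b=1$ if $n$ is
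odd and $\delta_b=3$ if $n$ is even.

\begin{prop}\label{GLeq}
The product of the $F_{ij}$, $(i,j)\in S_b$, with a suitable monomial is
admissible.
\end{prop}
\begin{proof}
Put $\kappa_u=a-u$ for $u\le a$ and $\kappa_u=u-1$ for $u>a$. Put
$$\tau_u=(u-a)^2-\tfrac12|u-a|,\qquad\mu_u=Tu,$$
where $T$ is large. The weights \eqref{yx} do not depend on $T$. As $T$ grows,
the weights \eqref{xy} tend to $-\infty$ if $i>j$ and to $+\infty$ if $i<j$. So
by (b) the initial term of $f_{ij}$ is $m_{ij}$ when $i>j$. For $i\ne a$ we have
$\tau_i<(i-a)^2\le\kappa_i^2$, and by (c) the initial term of $f_{ii}$ is
$m_{ii}$.

Now let $a<i<j$, so that $\kappa_j-\kappa_i=j-i$, and put $u_0=a+j-i$. Up to a
summand independent of $u$, the weight \eqref{yx} equals
$(u-u_0)^2-\frac12|u-a|$. On the integers this has a unique minimum, at $u=u_0$.
Hence the initial term of $f_{ij}$ is $-y_{iu_0}x_{u_0j}$. Each of its two
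variables determines $(i,j)$, so these terms are pairwise coprime. The variable
$x_{u_0j}$ is spare because $\kappa_j=j-1\ge u_0$. If $j>b+1$, then $y_{iu_0}$ is
spare as well, because $\kappa_i+u_0=a+j-1>n$. We conclude by (a).
\end{proof}

\subsection{The special linear group}
Let $S'$ consist of $(1,2)$ and of all pairs $(i,j)\ne(n,n)$ with $i\ge j$. If
$[g_1,g_2]\in H_2$, then $F_{ij}=0$ for all $(i,j)\in S'$. Moreover
\begin{equation}\label{size2}
|S'|=n^2-1-\dim H_2 .
\end{equation}

\begin{prop}\label{SLeq}
Let $n\ge5$. The product of $\det(1+x)-1$, $\det(1+y)-1$ and the $F_{ij}$,
$(i,j)\in S'$, with a suitable monomial is admissible.
\end{prop}
\begin{proof}
With $T$ large, choose
\begin{gather*}
\kappa_1=n-2,\quad\kappa_2=n-1,\quad\kappa_n=0,\quad
\kappa_u=u-2\ \ (3\le u\le n-1),\\
\tau_1=T,\quad\tau_u=(u-3)^2\ \ (u\ge2),\\
\mu_1=2n+1,\quad\mu_2=0,\quad\mu_u=Tu\ \ (u\ge3).
\end{gather*}
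The weights \eqref{yx} are bounded below independently of $T$. As in the previous
proof, $f_{ij}$ therefore has initial term $m_{ij}$ when $i>j$ and $i\ge3$. The
same holds for $f_{21}$. Indeed $w(m_{21})=2n+1$, whereas
$$w(y_{2u}x_{u1})=\tau_u+2u+(n-2)^2\ge5+(n-2)^2>2n+1$$
since $n\ge5$. By (c), $f_{ii}$ has initial term $m_{ii}$ for $2\le i\le n-1$.

In $f_{11}$ and $f_{12}$ the weights \eqref{xy} contain the summand $\tau_1=T$, so
only \eqref{yx} matters. We must minimize $\tau_u$ and $\tau_u-2u$ respectively,
and the initial terms are $-y_{13}x_{31}$ and $-y_{14}x_{42}$. All four variables
are spare, again since $n\ge5$.

The lowest forms of the two remaining polynomials are $\tr x$ and $\tr y$. The
initial term of $\tr x$ is $x_{nn}$. Among the $m_{ij}$ it divides only $m_{nn}$,
which we have not used. Finally $w(y_{22})=4n-4$ and $w(y_{11})=4n-3$, while
$w(y_{uu})\ge3T$ for $u\ge3$. So the initial term of $\tr y$ is the spare variable
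$y_{22}$. We conclude by (a).
\end{proof}

\section{Counting commutators}

For a finite group $\Gamma$ and a subgroup $H$ put
$$\Lambda(\Gamma,H)=
\frac{\#\{(g_1,g_2)\in\Gamma^2:[g_1,g_2]\in H\}}{|\Gamma|\,|H|}.$$

\begin{lem}\label{frob}
\begin{enumerate}
\item For every linear character $\psi$ of $H$,
$$\sum_\rho\frac{\dim\rho^{H,\psi}}{\dim\rho}\le\Lambda(\Gamma,H),$$
with equality if $\psi$ is trivial. Here $\rho$ runs through the irreducible
representations of $\Gamma$.
\item For every subgroup $\Gamma'$ of $\Gamma$,
$\Lambda(\Gamma,H)\le[\Gamma:\Gamma']\,\Lambda(\Gamma',H\cap\Gamma')$.
\end{enumerate}
\end{lem}
\begin{proof}
By the formula of Frobenius, the number of pairs with $[g_1,g_2]=g$ is
$|\Gamma|\sum_\rho\tr\rho(g)/\dim\rho$. Multiply by
$\overline{\psi(g)}/(|\Gamma||H|)$ and sum over $g\in H$ to get (1).

Put $H'=H\cap\Gamma'$. The ratio $\dim\rho^H/\dim\rho$ is at most the sum of the
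ratios $\dim\pi^{H'}/\dim\pi$ over the distinct irreducible constituents $\pi$ of
$\rho|_{\Gamma'}$. By Frobenius reciprocity a given $\pi$ occurs in at most
$[\Gamma:\Gamma']$ representations $\rho$. So (2) follows from the case of
equality in (1).
\end{proof}

\begin{prop}\label{count}
There is a constant $C$, depending only on $n$ and $p$, such that for all
$m\ge1$:
\begin{enumerate}
\item $\Lambda(\GL_n(R_m),H_b(R_m))\le Cq^{3n^2}m^{2n^2}q^{(1+\delta_b)m}$ for
$1\le b\le n-1$.
\item $\Lambda(\SL_n(R_m),H_2(R_m))\le Cq^{3n^2}m^{2n^2}$ if $n\ge5$.
\end{enumerate}
\end{prop}
\begin{proof}
In (1) we may replace $H_b$ by $\iota(H_b)$. So let $(G,H)$ be
$(\GL_n,\iota(H_b))$ or $(\SL_n,H_2)$. Let $\Phi$ be the admissible polynomial
from Proposition \ref{GLeq} or \ref{SLeq}, and put $r=|S_b|$ or $r=|S'|+2$
accordingly. Let $\Gamma'$ be the kernel of $G(R_m)\to G(\F_q)$.

Consider a pair $(1+x,1+y)$ of elements of $\Gamma'$ with commutator in $H(R_m)$.
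The lifts of $(x,y)$ form a ball of volume $q^{-2n^2m}$ in $(\varpi\oo)^{2n^2}$.
On this ball $r$ of the factors of $\Phi$ are divisible by $\varpi^m$, so
$|\Phi|\le q^{-rm}$. By Proposition \ref{volume} the number of such pairs is at
most $Cm^{2n^2}q^{(2n^2-r)m}$. Now
$$|\Gamma'|=q^{(m-1)\dim G},\qquad|H(R_m)\cap\Gamma'|=q^{(m-1)\dim H},$$
and the index of $\Gamma'$ is at most $q^{n^2}$. Lemma \ref{frob}(2) gives
$$\Lambda(G(R_m),H(R_m))\le Cq^{3n^2}m^{2n^2}q^{(2n^2-r-\dim G-\dim H)m}.$$
By \eqref{size} and \eqref{size2}, the number $2n^2-r-\dim G-\dim H$ is
$1+\delta_b$ in the first case and $0$ in the second.
\end{proof}

\section{Degenerate Whittaker vectors}

Nothing in this section depends on the characteristic of $K$. Fix $m\ge1$ and
write $R=R_m$. Choose a character $\theta$ of the additive group of $R$ which is
nontrivial on $\varpi^{m-1}R$. For $\cc=(c_1,\dots,c_{k-1})$ in
$\{0,\dots,m\}^{k-1}$ define a character of $U_k(R)$ and an integer by
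$$\psi_\cc(u)=\theta\Big(\sum_{j}\varpi^{m-c_j}u_{j,j+1}\Big),\qquad
\|\cc\|=\sum_{j}jc_j .$$
We abbreviate $V^{U_k(R),\psi_\cc}$ to $V_\cc$.

\subsection{Restriction to the mirabolic subgroup}
The following argument is the analogue over $R$ of the theory of derivatives of
Gelfand, Kazhdan, Bernstein and Zelevinsky (see \cite{BZ}).

\begin{lem}\label{mirabolic}
\begin{enumerate}
\item Every representation $V$ of $P_k(R)$ satisfies
$$\tfrac14\sum_\cc q^{\|\cc\|}\dim V_\cc\le\dim V\le\sum_\cc q^{\|\cc\|}\dim V_\cc .$$
\item If $V$ is a nonzero representation of $\SL_n(R)$, then
$V^{H_2(R),\psi_\cc}\ne0$ for some $\cc$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $P_{j+1}(R)=\GL_j(R)\ltimes R^j$. The characters of $R^j$ are the maps
$v\mapsto\theta(\xi v)$, where $\xi$ is a row vector. For $0\le c\le m$ the rows
with annihilator $\varpi^cR$ form one orbit under $\GL_j(R)$, represented by
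$\xi_c=(0,\dots,0,\varpi^{m-c})$. Its cardinality $\nu_j(c)$ is $1$ for $c=0$ and
$q^{jc}(1-q^{-j})$ for $c>0$. The group $P_j(R)$ fixes $\xi_c$, and so it acts on
the corresponding eigenspace of $R^j$. By induction on $k$,
$$\dim V=\sum_\cc\nu_1(c_1)\cdots\nu_{k-1}(c_{k-1})\dim V_\cc .$$
Since $\prod_{j\ge1}(1-q^{-j})>\frac14$, this proves (1).

For $j\ge2$ the group $\SL_j(R)$ has the same orbits on rows as $\GL_j(R)$. So a
nonzero representation of $P_{j+1}(R)\cap\SL_{j+1}(R)$ has a nonzero eigenspace
for one of the characters $\xi_c$, and this eigenspace is a representation of
$P_j(R)\cap\SL_j(R)$. Applying this for $j=n-1,\dots,2$ gives (2).
\end{proof}

\subsection{Large eigenspaces}
From now on we put
$$h=\lfloor n/2\rfloor,\qquad\gamma=\frac h{2n}.$$

\begin{prop}\label{large}
Let $V$ be a nonzero representation of $\GL_n(R)$. There are
$W\in\{V,V^\iota\}$ and $\cc\in\{0,\dots,m\}^{n-1}$ such that
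$$\dim W^{H_{h+1}(R),\psi_\cc}\ge\tfrac14(m+1)^{-n}(\dim V)^\gamma .$$
\end{prop}
\begin{proof}
First let $W$ be any representation of $\GL_n(R)$, let $\cc$ be arbitrary, and put
$W'=W^{H_{h+1}(R),\psi_\cc}$. Conjugation by $P_{h+1}(R)$ preserves $H_{h+1}(R)$
and does not change the entries $u_{j,j+1}$ of its elements. So $W'$ is a
representation of $P_{h+1}(R)$, and $W'_{(c_1,\dots,c_h)}=W_\cc$. Lemma
\ref{mirabolic}(1) gives
\begin{equation}\label{forward}
4\dim W'\ge q^{\sum_{j=1}^hjc_j}\dim W_\cc .
\end{equation}
Next restrict $W'$ to $\GL_h(R)$ and twist it by the automorphism $\iota$ of
$\GL_h$. In the twisted representation, the eigenspace of $U_h(R)$ indexed by
$(c_{h-1},\dots,c_1)$ contains $W_\cc$. The same lemma gives
\begin{equation}\label{backward}
4\dim W'\ge q^{\sum_{j=1}^h(h-j)c_j}\dim W_\cc .
\end{equation}

By the upper bound in Lemma \ref{mirabolic}(1) we can choose $\cc$ with
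$$q^{\|\cc\|}\dim V_\cc\ge(m+1)^{-n}\dim V.$$
Let $\cc^*=(c_{n-1},\dots,c_1)$, so that $(V^\iota)_{\cc^*}=V_\cc$. Apply
\eqref{forward} to $(V,\cc)$, and apply both \eqref{forward} and \eqref{backward}
to $(V^\iota,\cc^*)$. The three exponents of $q$ which appear are
$$L_1=\sum_{j=1}^hjc_j,\qquad L_2=\sum_{j=1}^hjc_{n-j},\qquad
L_3=\sum_{j=1}^h(h-j)c_{n-j}.$$
Every index between $1$ and $n-1$ is at most $h$ or at least $n-h$. Hence
$$hL_1+(n-h)L_2+nL_3=h\sum_{j=1}^h\big(jc_j+(n-j)c_{n-j}\big)\ge h\|\cc\|.$$
The coefficients on the left add up to $2n$, so $L_i\ge\gamma\|\cc\|$ for some
$i$. For the corresponding eigenspace $W'$ we get
$$4\dim W'\ge q^{\gamma\|\cc\|}\dim V_\cc\ge\big(q^{\|\cc\|}\dim V_\cc\big)^\gamma
\ge(m+1)^{-n}(\dim V)^\gamma,$$
as required.
\end{proof}

\begin{cor}\label{zeta}
The following inequalities hold.
\begin{enumerate}
\item $\zeta_{\GL_n(R)}(1-\gamma)\le8(m+1)^{2n}\Lambda(\GL_n(R),H_{h+1}(R))$.
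\item $\zeta_{\GL_n(R)}(1)\le(m+1)^n\Lambda(\GL_n(R),H_1(R))$.
\item $\zeta_{\SL_n(R)}(1)\le(m+1)^n\Lambda(\SL_n(R),H_2(R))$.
\end{enumerate}
\end{cor}
\begin{proof}
Write $H=H_{h+1}(R)$. For an irreducible representation $\rho$ of $\GL_n(R)$,
Proposition \ref{large} gives
$$(\dim\rho)^{\gamma-1}\le4(m+1)^n\sum_\cc
\frac{\dim\rho^{H,\psi_\cc}+\dim(\rho^\iota)^{H,\psi_\cc}}{\dim\rho}.$$
Sum over $\rho$ and apply Lemma \ref{frob}(1) to each of the $(m+1)^{n-1}$ values
of $\cc$. This proves (1). In (2) and (3), Lemma \ref{mirabolic} shows that every
irreducible representation has a nonzero $\psi_\cc$-eigenspace for the subgroup in
question and some $\cc$. We then sum in the same way.
\end{proof}

\section{Representation growth of $\SL_n(\oo)$}

The preceding sections combine to give our main result.

\begin{thm}\label{main}
Let $q$ be a power of a prime $p$, let $\oo=\F_q[[\varpi]]$ and let $n\ge2$.
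\begin{enumerate}
\item $\alpha(\SL_n(\oo))\le\frac34+\frac6{n-1}$.
\item If $(n,p)$ is neither $(3,3)$ nor $(4,2)$, then $\alpha(\SL_n(\oo))\le1$.
\end{enumerate}
\end{thm}

For $n=2$ the abscissa equals $1$, by \cite{J} for odd $p$ and by \cite{MS} for
$p=2$. So we continue to assume that $n\ge3$. The proof uses two elementary
lemmas, which hold in any characteristic.

\begin{lem}\label{GLtoSL}
Let $e_m$ be the index of the group of $n$-th powers in $R_m^\times$. For $s\ge0$,
$$\zeta_{\SL_n(R_m)}(s)\le2q^{-m}e_m^{2+s}\,\zeta_{\GL_n(R_m)}(s).$$
\end{lem}
\begin{proof}
Let $\Delta$ be the product of $\SL_n(R_m)$ and the group of scalar matrices. It
is normal of index $e_m$ in $\GL_n(R_m)$. There are $e_m$ scalar matrices of
determinant $1$, so each irreducible representation of $\SL_n(R_m)$ has
$|R_m^\times|/e_m\ge q^m/(2e_m)$ extensions to $\Delta$. Each irreducible
representation $\pi$ of $\Delta$ occurs in an irreducible representation $\rho$ of
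$\GL_n(R_m)$ with $\dim\rho\le e_m\dim\pi$. By Clifford's theorem, at most $e_m$
distinct $\pi$ occur in a given $\rho$. Hence
$\zeta_\Delta(s)\le e_m^{1+s}\zeta_{\GL_n(R_m)}(s)$, and the lemma follows.
\end{proof}

\begin{lem}\label{levels}
Suppose that $\zeta_{\SL_n(R_m)}(s_0)\le Cq^{\lambda m}$ for all $m\ge1$. Then for
$s\ge s_0$
$$\zeta_{\SL_n(\oo)}(s)\le1+2^{s-s_0}C\sum_{m\ge1}q^{(\lambda-(n-1)(s-s_0))m}.$$
In particular $\alpha(\SL_n(\oo))\le s_0+\lambda/(n-1)$.
\end{lem}
\begin{proof}
It is enough to show that an irreducible representation $\rho$ of level $m\ge1$
has dimension at least $\frac12q^{(n-1)m}$. The kernel of
$\SL_n(R_m)\to\SL_n(R_{m-1})$ is generated by the conjugates of the elementary
matrices $1+aE_{1n}$ with $a\in\varpi^{m-1}R_m$. So the restriction of $\rho$ to
the subgroup $R_m^{n-1}$ of $P_n(R_m)$ contains a character given by a unimodular
row. Its orbit under $\SL_{n-1}(R_m)$ has $q^{(n-1)m}(1-q^{1-n})$ elements.
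\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $s_0=1-\gamma$ and $\lambda=\delta_{h+1}+2+s_0$. Combine Corollary
\ref{zeta}(1), Proposition \ref{count}(1) and Lemma \ref{GLtoSL}, using
$e_m\le q^m$. For every $\varepsilon>0$ we obtain a constant $C$ such that
\begin{equation}\label{key}
\zeta_{\SL_n(R_m)}(s_0)\le Cq^{(\lambda+\varepsilon)m}\qquad(m\ge1).
\end{equation}
If $n$ is even, then $s_0=\frac34$ and $\lambda=\frac{23}4$. If $n$ is odd, then
$s_0=\frac34+\frac1{4n}$ and $\lambda\le4$. In both cases
\begin{equation}\label{constant}
s_0+\frac\lambda{n-1}\le\frac34+\frac6{n-1},
\end{equation}
and (1) follows from Lemma \ref{levels}.

For (2) it suffices, by the same lemma, to bound $\zeta_{\SL_n(R_m)}(1)$ by a
polynomial in $m$. For $n\ge5$ such a bound is given by Corollary \ref{zeta}(3)
and Proposition \ref{count}(2). In the remaining cases $n$ is nonzero in $K$. The
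$n$-th powers then have finite index in $\oo^\times$, so $e_m$ is bounded. Now use
Lemma \ref{GLtoSL}, Corollary \ref{zeta}(2) and Proposition \ref{count}(1) with
$b=1$, recalling that $\delta_1=0$.
\end{proof}

\subsection{Arithmetic groups}
To treat all places of a function field at once we must remove the factor
$q^{3n^2}$ from Proposition \ref{count}. For an affine scheme $X$ of finite type
over $\F_p$, let $X_m$ be the jet scheme defined by $X_m(A)=X(A[t]/t^m)$. The
following property of jet schemes is known (compare \cite{Mu}). We give a proof
which is valid in positive characteristic.

\begin{lem}\label{jets}
If $X$ is nonempty, then $\dim X_{lm}\ge l\dim X_m$ for all $l,m\ge1$.
\end{lem}
\begin{proof}
We work over an algebraic closure $k$ of $\F_p$. Let $\mathbb A^l$ be the space of
monic polynomials $f(t)$ of degree $l$. Weil restriction gives a scheme of finite
type $W\to\mathbb A^l$ whose fibre at $f$ represents
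$A\mapsto X(A[t]/f^m)$. Choose a point $\xi\in X(k[s]/s^m)$ on a component of $X_m$
of maximal dimension. The substitution $s\mapsto f$ turns $\xi$ into a section of
$W\to\mathbb A^l$. If $f$ has distinct roots, this substitution identifies
$k[s]/s^m$ with each of the $l$ local factors of $k[t]/f^m$. The fibre at $f$ is
then $X_m^l$, and the section passes through $(\xi,\dots,\xi)$. The fibre at
$f=t^l$ is $X_{lm}$. The lemma follows from the upper semicontinuity of the local
dimension of fibres.
\end{proof}

\begin{lem}\label{uniform}
The constant $C$ in \eqref{key} can be chosen to depend only on $n$, $p$ and
$\varepsilon$.
\end{lem}
\begin{proof}
Write $H=H_{h+1}$, $\delta=\delta_{h+1}$ and
$\Lambda_m=\Lambda(\GL_n(R_m),H(R_m))$. Since $q\ge2$, a polynomial in $m$ is
bounded by a constant times $q^{\varepsilon m}$, uniformly in $q$. So it suffices
to prove, for every $\varepsilon>0$, that
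$\Lambda_m\le Cq^{(1+\delta+\varepsilon)m}$ with $C$ independent of $q$ and $m$.
For $m\ge6n^2/\varepsilon$ this follows from Proposition \ref{count}(1).

Let $X\subset\GL_n\times\GL_n$ be the inverse image of $H$ under the commutator
map, over $\F_p$, and put $\beta=n^2+\dim H+1+\delta$. We have
$$|X_m(\F_q)|=\Lambda_m\,|\GL_n(R_m)|\,|H(R_m)|.$$
Let $q$ run through the powers of $p$. Proposition \ref{count}(1) and the
Lang--Weil estimates give $\dim X_m\le\beta m+3n^2$ for all $m$. By Lemma
\ref{jets}, with $l\to\infty$, we get $\dim X_m\le\beta m$. Hence
$|X_m(\F_q)|\le C_mq^{\beta m}$ with $C_m$ independent of $q$. As
$|\GL_n(R_m)|\ge\frac14q^{n^2m}$, it follows that
$\Lambda_m\le4C_mq^{(1+\delta)m}$. This handles the finitely many remaining values
of $m$.
\end{proof}

\begin{thm}
Let $S$ be a finite nonempty set of places of a global function field, and let
$\mathcal O$ be the ring of $S$-integers. For $n\ge3$,
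$$\alpha(\SL_n(\mathcal O))\le\frac34+\frac7{n-1}.$$
\end{thm}
\begin{proof}
Let $\rho$ be a finite dimensional complex representation of $\SL_n(\mathcal O)$.
The matrices $1+aE_{12}$ form an infinite abelian group of exponent $p$, whose
image under $\rho$ is finite. So one of them, with $a\ne0$, lies in the kernel. By
the commutator relations the kernel contains all elementary matrices with
off-diagonal entry in $a\mathcal O$. By the theorem of Bass, Milnor and Serre
\cite{BMS}, the normal subgroup generated by these is the kernel of the surjection
$\SL_n(\mathcal O)\to\SL_n(\mathcal O/a\mathcal O)$. Consequently, as in
\cite{LL},
$$\zeta_{\SL_n(\mathcal O)}(s)=\prod_{v\notin S}\zeta_{\SL_n(\oo_v)}(s),$$
where $\oo_v\simeq\F_{q_v}[[\varpi]]$ is the completion of $\mathcal O$ at $v$.

Let $s>\frac34+\frac7{n-1}$. By \eqref{constant} there is an $\varepsilon>0$ with
$(n-1)(s-s_0)\ge\lambda+1+2\varepsilon$. Lemmas \ref{uniform} and \ref{levels}
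give $\zeta_{\SL_n(\oo_v)}(s)\le1+Cq_v^{-1-\varepsilon}$ with $C$ independent of
$v$. Since $\sum_vq_v^{-1-\varepsilon}$ converges, so does the product.
\end{proof}

\section{Local fields of characteristic $0$}

Now let $K$ be a finite extension of $\mathbb Q_p$. The characteristic entered the
proof of Theorem \ref{main} only through Proposition \ref{volume}. Here that
result can be replaced by a standard application of resolution of singularities.

\begin{lem}\label{volume0}
Let $\Phi\in\Z[z_1,\dots,z_d]$ be admissible. There are an integer $l\ge1$ and a
constant $C$ such that for all $M\ge1$
$$\vol\{z\in(\varpi^l\oo)^d:|\Phi(z)|\le q^{-M}\}\le CM^dq^{-M}.$$
\end{lem}
\begin{proof}
We may take the weights $w_i$ of the variables to be integers. After adding the
same large integer to all of them, $\pm z_1\cdots z_d$ is the initial term of
$\Phi$ itself. The family
$$t^{-(w_1+\dots+w_d)}\,\Phi(t^{w_1}z_1,\dots,t^{w_d}z_d)$$
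then specializes to $\pm z_1\cdots z_d$ at $t=0$. The log canonical threshold at
the origin is lower semicontinuous in families \cite{DK}. So the pair
$(\mathbb A^d,\operatorname{div}\Phi)$ is log canonical on a Zariski neighbourhood
of the origin. Choose $l$ such that this neighbourhood contains
$(\varpi^l\oo)^d$.

Take a log resolution of the pair over $K$. As in \cite[Sect.~8.2]{I}, the inverse
image of $(\varpi^l\oo)^d$ is covered by finitely many charts $\oo^d$ on which the
absolute values of $\Phi$ and of the Jacobian are constant multiples of
$\prod|y_i|^{N_i}$ and $\prod|y_i|^{\nu_i-1}$. Here $\nu_i\ge1$, and log
canonicity says that $\nu_i\ge N_i$. Let $v_i\ge0$ be the valuation of $y_i$. The
condition $|\Phi|\le q^{-M}$ implies $\sum\nu_iv_i\ge M-M_0$ for a constant $M_0$.
So each chart contributes at most a constant times the sum of
$q^{-\sum\nu_iv_i}$ over these $v$, which is $O(M^dq^{-M})$.
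\end{proof}

\begin{thm}
Let $\oo$ be the ring of integers of a finite extension of $\mathbb Q_p$. For all
$n\ge2$,
$$\alpha(\SL_n(\oo))\le\min\Big(1,\ \frac34+\frac6{n-1}\Big).$$
\end{thm}
\begin{proof}
For $n=2$ see \cite{HS}. For $n\ge3$ and $m\ge l$, repeat the proof of Proposition
\ref{count} with Lemma \ref{volume0} in place of Proposition \ref{volume}, taking
for $\Gamma'$ the kernel of $G(R_m)\to G(R_l)$. This gives the same inequalities,
with a constant which now depends on $K$. The proof of Theorem \ref{main} then
applies unchanged. There are no exceptional cases, because $n$ is nonzero in $K$.
\end{proof}

\end{document}
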